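\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}

\newcommand\CC{\mathcal C}
\newcommand\DD{\mathcal D}
\newcommand\PP{\mathcal P}
\newcommand\TT{\mathcal S}
\newcommand\FF{\mathcal F}
\newcommand\BC{\mathbb C}
\newcommand\BZ{\mathbb Z}
\newcommand\ot{\otimes}
\newcommand\du{^{\vee}}
\newcommand\inv{^{-1}}
\newcommand\ad{{\operatorname{ad}}}
\DeclareMathOperator\id{id}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\ptr{ptr}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\len{len}

\title{Finiteness Theorems for Braided Tensor Categories}
\author{Claude}
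\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every finitely generated tensor $C^*$-category with a unitary
braiding arises, by taking invariants under a compact Lie group, from a
subcategory of the product of a braided fusion category and a pointed category.
This extends the Doplicher--Roberts theorem from symmetries to braidings. In
particular, all dimensions in a unitary braided category, and so the
statistical dimensions of all finite index sectors of conformal nets, are
cyclotomic integers. Without unitarity, we use higher Frobenius-Schur indicators
to prove a converse of Vafa's theorem: a finitely generated semisimple ribbon
category of moderate growth with non-degenerate $S$-matrix is finite if its
twist has finite order.
\end{abstract}

\maketitle

\section*{Introduction}

Higher Frobenius-Schur indicators were studied for semisimple Hopf algebras by
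Kashina, Sommerh\"auser and Zhu \cite{KSZ}, and were defined for objects of
linear pivotal categories by Ng and Schauenburg \cite{NS1}. The definition puts
no restriction on the number of simple objects, and neither does the theorem
that indicators are cyclotomic integers. The deeper arithmetic of tensor
categories, on the other hand, has been developed for fusion categories. In
that setting twists are roots of unity by the theorem of Anderson, Moore and
Vafa \cite{AM,Va}, dimensions are cyclotomic by Etingof, Nikshych and Ostrik
\cite{ENO}, and the sequence of indicators of an object is periodic \cite{NS2}.

One would like to know what lies outside that setting. For symmetric categories
the answer is classical: by Doplicher and Roberts \cite{DR} the unitary ones
come from compact groups, and by Deligne \cite{De} those of moderate growth come
from affine supergroups. Categories with a unitary braiding arise from
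superselection sectors in low-dimensional quantum field theory \cite{FRS,Lo},
where there is no reason to assume that there are finitely many simple objects.
They have been classified under strong assumptions on a generating object.
Wenzl treated the cases where the braiding generates a Hecke or a
Birman-Murakami-Wenzl algebra \cite{We1,We2}, and Fr\"ohlich and Kerler
treated generators of dimension less than two \cite{FK}. For an arbitrary
generator, Longo and Roberts proved amenability \cite{LR}, and M\"uger showed
how to remove the transparent objects by a crossed product \cite{Mu}. We know of
no earlier description of what remains after this removal.

We show here that what remains is finite, up to invertible objects. Let $\CC$
be a unitary braided category generated by finitely many objects. Our main
result, Theorem \ref{main}, provides a unitary braided \emph{fusion} category
$\DD_0$, a pointed braided category $\PP$ with simple objects indexed by a
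lattice $\BZ^k$, and a compact Lie group $G$ acting on a full subcategory of
$\DD_0\boxtimes\PP$, such that the morphisms of $\CC$ are exactly the
$G$-invariant morphisms. Thus fusion categories, abelian braidings and compact
groups account for all unitary braid statistics. In particular, every
dimension in every unitary braided category already occurs in a fusion
category. A finitely generated unitary braided category without non-trivial
transparent or invertible simple objects is automatically modular.

The proof plays two estimates against each other. The first says that
$\dim\End(V^{\ot n})$ falls short of $d(V)^{2n}$ by at most a polynomial factor.
This is a quantitative form of the amenability theorem of \cite{LR}. The idea of
bounding such dimensions from below by lifts of permutations is familiar from
the symmetric case, and was used for braidings by Etingof and Penneys \cite{EP}.
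The second estimate says that an object whose monodromy with the generators is
nearly scalar has exactly scalar monodromy. It is modelled on the treatment of
elements near the identity in the classical proofs of Jordan's theorem on finite
linear groups. We connect the two by averaging the characters of the fusion ring
that are defined by the monodromy; these characters go back to Rehren \cite{Re}.

Unitarity cannot simply be dropped, because of quantum groups at generic
parameters. We do not obtain a classification without it. We do prove that
indicators can replace positivity when the twist has finite order. This
yields a converse to the theorem of Anderson, Moore and Vafa, Theorem
\ref{converse}.

Section 1 fixes conventions and recalls M\"uger's crossed product. The two
estimates are proved in Sections 2 and 3, and combined in Section 4 to show that
the adjoint subcategory is finite once the transparent bosons have been removed.
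Section 5 deduces the structure theorem, and Section 6 draws consequences for
dimensions, twists and indicators. Section 7, which does not depend on Sections
2--6, treats categories that need not be unitary.

\section{Preliminaries}

All categories are essentially small, $\BC$-linear, semisimple, rigid monoidal
categories with finite-dimensional morphism spaces and simple unit object $I$.
They may have infinitely many simple objects. We write $\Irr(\CC)$ for the set
of isomorphism classes of simple objects, $K(\CC)$ for the Grothendieck ring,
and $[X:V]$ for the multiplicity of a simple object $V$ in $X$. Pivotal
categories are taken to be strict, as we may by \cite[Theorem 2.2]{NS1}.

A \emph{subcategory} is full and closed under tensor products, duals, direct
sums and direct summands. We call $\CC$ \emph{finitely generated} if some finite
set of objects lies in no proper subcategory, and a \emph{fusion category} if
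$\Irr(\CC)$ is finite. The \emph{adjoint subcategory} $\CC_\ad$ is generated by
the objects $V\du\ot V$ with $V$ simple. It is the trivial component of the
universal grading of $\CC$ \cite{GN}, in which simple objects $V,W$ have the same
degree if and only if $V\du\ot W\in\CC_\ad$. If $\CC$ is braided, the grading
group is abelian.

Let $\CC$ be a ribbon category with braiding $c$, twist $\theta$, pivotal trace
$\ptr$ and dimension $d$. Put
\[
M_{V,W}=c_{W,V}c_{V,W},\qquad s_{V,W}=s_{W,V}=\ptr(M_{V,W}).
\]
Then $\theta_{V\ot W}=M_{V,W}(\theta_V\ot\theta_W)$. We say that $V$
\emph{centralizes} $W$ if $M_{V,W}=\id$, and that $V$ is \emph{transparent} if it
centralizes every object. The objects centralizing a given one form a
subcategory. If $W$ is simple, the partial trace of $M_{V,W}$ over $V$ is the
scalar
\[
\chi_W(V)=s_{V,W}/d(W),
\]
and $\chi_W\colon K(\CC)\to\BC$ is a ring homomorphism.

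A \textbf{unitary braided category} is a tensor $C^*$-category with conjugates,
direct sums, subobjects and simple unit, together with a braiding whose
components are unitary. Such a category has a canonical ribbon structure,
preserved by unitary braided functors; see \cite{LR,Mu}. Its trace is positive
and faithful, every non-zero object has dimension at least $1$, and the partial
trace of $c_{V,V}$ is the unitary $\theta_V$. For simple $W$ we have
$\chi_W(V\du)=\overline{\chi_W(V)}$. For non-zero $V,W$ put
\[
m(V,W)=\frac{s_{V,W}}{d(V)d(W)}.
\]
This is the value of a faithful state on the unitary $M_{V,W}$. Hence
$|m(V,W)|\le1$, with equality if and only if $M_{V,W}$ is a scalar, and
$m(V,W)=1$ if and only if $V$ centralizes $W$.

\begin{defn}
A unitary braided category is \textbf{reduced} if $I$ is its only transparent
simple object with trivial twist.
\end{defn}

\begin{lem}\label{fermion}
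A reduced category has at most two transparent simple objects, and they are
invertible. If $V$ is simple, then $I$ is the only transparent simple summand of
$V\du\ot V$.
\end{lem}
\begin{proof}
Let $f\not\cong I$ be transparent and simple. The twist of $f\du\ot f$ is the
scalar $\theta_f^2$, and $I$ is a summand, so $\theta_f=-1$. If $f'$ is any other
such object, or $f$ itself, then $f\du\ot f'$ is transparent with trivial twist,
hence a multiple of $I$. It follows that $f$ is invertible and $f'\cong f$.
Finally $\theta_{f\ot V}=-\theta_V$, so $f\ot V\not\cong V$, and $f$ does not
occur in $V\du\ot V$.
\end{proof}

We will use the following results of Doplicher and Roberts \cite{DR} and M\"uger
\cite[Sections 3 and 4]{Mu}. Let $\CC$ be a unitary braided category with
$\Irr(\CC)$ countable, and let $\TT$ be a subcategory consisting of transparent
objects with trivial twist. Then $\TT\simeq\Rep(G)$ for a compact group $G$.
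There are a unitary braided category $\CC\rtimes\TT$ and a faithful unitary
braided functor $\FF\colon\CC\to\CC\rtimes\TT$ with these properties:
\begin{enumerate}
\item[(M1)] Every object of $\CC\rtimes\TT$ is a summand of some $\FF(V)$, and
$\FF(S)$ is a multiple of $I$ for $S\in\TT$.
\item[(M2)] We have
\[
(\CC\rtimes\TT)(\FF(V),\FF(W))\cong\bigoplus_{S\in\Irr(\TT)}\CC(S\ot V,W)\ot H_S,
\]
where $H_S$ runs through the irreducible representations of $G$, and $H_I$ is
trivial.
\item[(M3)] The group $G$ acts on $\CC\rtimes\TT$ by unitary braided
automorphisms fixing the image of $\FF$. On the space in (M2) it acts through the
factors $H_S$. In particular, the invariants in that space are $\FF(\CC(V,W))$.
\end{enumerate}

\begin{lem}\label{reduce}
If $\TT$ consists of all transparent objects with trivial twist, then
$\CC\rtimes\TT$ is reduced.
\end{lem}
\begin{proof}
Let $Y$ be transparent and simple with $\theta_Y=1$. It is a summand of $\FF(V)$
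for some simple $V$. The projection onto the largest transparent subobject of
$\FF(V)$ is non-zero and $G$-invariant, so it is the identity by (M3). Since
$\FF$ is faithful, $V$ is transparent, and $\theta_V=\theta_Y=1$. Thus $V\in\TT$
and $Y\cong I$.
\end{proof}

\section{The growth of endomorphism algebras}

\begin{prop}\label{growth}
Let $V$ be a non-zero object of a unitary braided category, and let $d=d(V)$.
Then for all $n\ge1$
\[
\dim\End(V^{\ot n})\ \ge\ d^{2n}\prod_{j=1}^n\frac{j}{d^2+j-1}
\ \ge\ \frac{d^{2n}}{(en)^{d^2-1}}.
\]
\end{prop}
\begin{proof}
Fix $n\geq 0$. Put $A=\End(V^{\ot n})$ and $B=\End(V^{\ot(n+1)})$, and regard $A$
as a subalgebra of $B$ through $a\mapsto a\ot\id_V$. Let $\tau$ be the normalized
trace on $B$. Let $\mathbb E\colon B\to A$ be $d\inv$ times the partial trace over
the last factor. This is a $*$-preserving $A$-bimodule map with
$\tau\mathbb E=\tau$. Give $A$ and $B$ the inner product
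$\langle a,b\rangle=\tau(ab^*)$.

Let $\sigma_i\in B$ be the braiding of the factors $i$ and $i+1$. Put
\[
u_j=\sigma_n\sigma_{n-1}\cdots\sigma_j\quad(1\le j\le n),\qquad u_{n+1}=1.
\]
The braid relations give $u_j\sigma_i=\sigma_{i-1}u_j$ for $j<i\le n$. So for
$j<k$ we have
\[
u_ju_k^*=(\sigma_{k-1}\inv\cdots\sigma_{n-1}\inv)\,\sigma_n\,
(\sigma_{n-1}\cdots\sigma_j),
\]
where the two expressions in parentheses, which may be empty, are unitaries in
$A$. Now $\mathbb E(\sigma_n)=d\inv(\id\ot\theta_V)$. Hence $\mathbb E(u_ju_k^*)$
is $d\inv$ times a unitary of $A$ whenever $j\ne k$.

Consider the linear map
\[
\Phi\colon A^{n+1}\to B,\qquad (a_1,\dots,a_{n+1})\mapsto\sum_ja_ju_j,
\]
and the positive operator $\Gamma=\Phi^*\Phi$ on $A^{n+1}$. The $(k,j)$ block of
$\Gamma$ is right multiplication by $\mathbb E(u_ju_k^*)$. Because $\tau$ is a
trace, right multiplication by a unitary is a unitary operator on $A$. Thus the
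diagonal blocks of $\Gamma$ are identities, and the other blocks are $d\inv$
times unitary operators. For the ordinary operator trace this gives
\[
\Tr(\Gamma)=(n+1)\dim A,\qquad
\Tr(\Gamma^2)=(n+1)\Bigl(1+\frac n{d^2}\Bigr)\dim A.
\]
By the Cauchy-Schwarz inequality for the non-zero eigenvalues of $\Gamma$,
\[
\dim B\ge\rank\Gamma\ge\frac{\Tr(\Gamma)^2}{\Tr(\Gamma^2)}
=\frac{(n+1)d^2}{d^2+n}\dim A.
\]
The first inequality of the proposition follows by induction. The second follows
from $\prod_{j\le n}\bigl(1+(d^2-1)/j\bigr)\le\exp\bigl((d^2-1)(1+\log n)\bigr)$.
\end{proof}

\section{A gap for the monodromy}

The next inequality says that if $W$ has nearly scalar monodromy with $X$, then
every simple summand of $W\ot W\du$ nearly centralizes $X$. What matters is that
the bound does not involve the dimension of $W$.

\begin{lem}\label{triangle}
Let $Y,W$ be simple objects of a unitary braided category $\CC$ such that $W$ is
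a summand of $Y\ot W$. Then for every non-zero object $X$
\[
1-\re m(X,Y)\le4\bigl(1-|m(X,W)|\bigr).
\]
\end{lem}
\begin{proof}
Choose an isometry $w\colon W\to Y\ot W$. Then $v=\id_X\ot w$ is a unit vector in
the Hilbert space $\CC(X\ot W,X\ot Y\ot W)$ with inner product
\[
\langle a,b\rangle=\frac{\ptr(b^*a)}{d(X)d(W)}.
\]
The automorphisms
\[
P=M_{X,Y}\ot\id_W,\qquad
Q=(c_{X,Y}\inv\ot\id_W)(\id_Y\ot M_{X,W})(c_{X,Y}\ot\id_W)
\]
of $X\ot Y\ot W$ act unitarily on this space. By the hexagon axioms
$PQ=M_{X,Y\ot W}$.

The partial trace of $P$ over $X$ is the scalar $\chi_Y(X)$. In the partial trace
of $Q$ over $X$, the closed strand encircles $W$ and can be pulled off $Y$, so
this partial trace is the scalar $\chi_W(X)$. Also $PQv=vM_{X,W}$ by naturality.
Therefore
\[
\langle Pv,v\rangle=m(X,Y),\qquad
\langle Qv,v\rangle=\langle PQv,v\rangle=m(X,W).
\]
Choose $\lambda$ with $|\lambda|=1$ and $\lambda m(X,W)=|m(X,W)|$. Then
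\[
\|\lambda Qv-v\|^2=\|\lambda PQv-v\|^2=2-2|m(X,W)|,
\]
and so
\[
\|Pv-v\|\le\|P(v-\lambda Qv)\|+\|\lambda PQv-v\|=2\sqrt{2-2|m(X,W)|}.
\]
The square of the left hand side is $2-2\re m(X,Y)$.
\end{proof}

\begin{prop}\label{gap}
Let $\DD$ be a reduced category generated by simple objects $X_1,\dots,X_r$, and
put $Z=\bigoplus_iX_i\du\ot X_i$. There is $\epsilon\in(0,1)$ such that every
simple object $W$ either centralizes $Z$ or satisfies
\[
0\le\chi_W(Z)\le d(Z)-\epsilon.
\]
\end{prop}
\begin{proof}
Let $Y\not\cong I$ be a simple summand of $Z$. By Lemma \ref{fermion} it is not
transparent. As the $X_i$ generate $\DD$, we have $\re m(X_i,Y)<1$ for some $i$.
There are finitely many such $Y$, so we can choose $\epsilon\in(0,1)$ with
\[
\max_i\bigl(1-\re m(X_i,Y)\bigr)\ge4\epsilon
\]
for all of them. For any simple $W$ we have
\begin{equation}\label{chiZ}
\chi_W(Z)=\sum_i|\chi_W(X_i)|^2=\sum_id(X_i)^2|m(X_i,W)|^2\ge0.
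\end{equation}
If $|m(X_i,W)|\le1-\epsilon$ for some $i$, this is at most $d(Z)-\epsilon$.

Otherwise $1-|m(X_i,W)|<\epsilon$ for all $i$. By Lemma \ref{triangle}, $W$ is
then not a summand of $Y\ot W$ for any of the objects $Y$ above. Hence
\[
\dim\End(X_i\ot W)=\dim\DD(W,X_i\du\ot X_i\ot W)=1
\]
for all $i$. Each $M_{X_i,W}$ is therefore a scalar. Now \eqref{chiZ} gives
$\chi_W(Z)=d(Z)$, which means that $W$ centralizes $Z$.
\end{proof}

\section{Finiteness I}

Throughout this section $\DD$ is a finitely generated reduced category, and
$X_1,\dots,X_r$, $Z$ and $\epsilon$ are as in Proposition \ref{gap}. Every simple
object $V$ is a summand of a tensor product of the $X_i$ and their duals. Since
$K(\DD)$ is commutative, $V\du\ot V$ is then a summand of a power of $Z$. Thus
$Z$ generates $\DD_\ad$. Let $\mathsf A\subset\Irr(\DD)$ be the set of simple
objects that centralize $Z$, or equivalently all of $\DD_\ad$.

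\begin{thm}\label{adjoint}
The adjoint subcategory of a finitely generated reduced unitary braided category
is a fusion category.
\end{thm}
\begin{proof}
Put $B=I\oplus X_1\oplus\dots\oplus X_r$. For each $k$ define a finitely supported
probability measure on $\Irr(\DD)$ by
\[
\mu_k(W)=\frac{[B^{\ot k}:W]\,d(W)}{d(B)^k}.
\]
If $Y$ is simple, the symmetry of $s$ and the multiplicativity of $\chi_Y$ give
\[
\sum_W\mu_k(W)\chi_W(Y)=\frac{s_{B^{\ot k},Y}}{d(B)^k}=d(Y)\,m(B,Y)^k.
\]
If $|m(B,Y)|=1$, then $M_{B,Y}$ is a scalar. This scalar is $1$, because $I$ is a
summand of $B$, and so $Y$ is transparent. Conversely, a transparent simple $Y$
has $m(B,Y)=1$, and $d(Y)=1$ by Lemma \ref{fermion}. Consequently, for every
object $X$,
\begin{equation}\label{average}
\lim_{k\to\infty}\sum_W\mu_k(W)\chi_W(X)=t(X),
\qquad\text{where}\quad t(X)=\sum_f[X:f]
\end{equation}
and $f$ runs through the transparent simple objects, of which there are at most
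two.

Let $q$ be a limit point of the sequence $\mu_k(\mathsf A)$. We apply
\eqref{average} to $X=V\ot Z^{\ot n}$ with $V\in\DD_\ad$. For $W\in\mathsf A$ we
have $\chi_W(X)=d(V)d(Z)^n$. For all other $W$, Proposition \ref{gap} gives
$|\chi_W(X)|\le d(V)(d(Z)-\epsilon)^n$. Therefore
\begin{equation}\label{estimate}
\left|\frac{t(V\ot Z^{\ot n})}{d(Z)^n}-q\,d(V)\right|
\le d(V)\left(1-\frac\epsilon{d(Z)}\right)^n.
\end{equation}

We claim that $q>0$. If $q=0$, then \eqref{estimate} with $V=I$ shows that
$t(Z^{\ot2n})/d(Z)^{2n}$ decays exponentially in $n$. But $Z$ is self-dual, so
\[
t(Z^{\ot2n})\ge[Z^{\ot2n}:I]=\dim\End(Z^{\ot n}).
\]
This contradicts Proposition \ref{growth}.

Now let $F$ be a finite subset of $\Irr(\DD_\ad)$. For each $f$, the objects
$f\ot Y$ with $Y\in F$ are simple and pairwise non-isomorphic. Hence
\[
\sum_{Y\in F}d(Y)\,t(Y\du\ot Z^{\ot n})
=\sum_f\sum_{Y\in F}d(f\ot Y)\,[Z^{\ot n}:f\ot Y]\le2\,d(Z)^n.
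\]
Divide by $d(Z)^n$, let $n\to\infty$, and use \eqref{estimate}. We obtain
\[
q\sum_{Y\in F}d(Y)^2\le2.
\]
So $\DD_\ad$ has at most $2/q$ simple objects.
\end{proof}

\begin{cor}\label{orbits}
The set $\mathsf A$ is a group of invertible objects, and it has finitely many
orbits on $\Irr(\DD)$.
\end{cor}
\begin{proof}
Let $W\in\mathsf A$. By \eqref{chiZ} we have $|m(X_i,W)|=1$ for all $i$. Thus
\[
m(X_i,W\du\ot W)=|m(X_i,W)|^2=1,
\]
so $W\du\ot W$ is transparent. By Lemma \ref{fermion} it is isomorphic to $I$.
Hence $\mathsf A$ consists of invertible objects, and it is clearly a group.

Put $R=\sum_Yd(Y)[Y]$, where $Y$ runs through the finite set $\Irr(\DD_\ad)$. Then
$[Y]R=d(Y)R$ for all such $Y$. Hence $\chi_V(R)\ne0$ is possible only if $\chi_V$
agrees with $d$ on $K(\DD_\ad)$, that is, if $V\in\mathsf A$.

The ring $K(\DD_\ad)$ has finitely many characters. Suppose that $\chi_W$ and
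$\chi_{W'}$ restrict to the same one. Then
\begin{align*}
\sum_V[W\du\ot W':V]\,d(V)\chi_V(R)
&=\sum_Yd(Y)\,s_{W\du\ot W',Y}
=\sum_Y\overline{s_{W,Y}}\,s_{W',Y}\\
&=d(W)d(W')\sum_Y|\chi_W(Y)|^2>0.
\end{align*}
So $W\du\ot W'$ has a summand $a\in\mathsf A$, and $W'\cong W\ot a$.
\end{proof}

\begin{remark}
Theorem \ref{adjoint} fails for categories that are not reduced, even when there
are only two transparent simple objects. Take the category of $\BZ$-graded Hilbert
spaces with braiding $e^{i\alpha xy}$ in degrees $x,y$, where $\alpha/\pi$ is
irrational. Its equivariantization under $x\mapsto-x$ has the fusion rules of
$O(2)$, and hence an infinite adjoint subcategory.
\end{remark}

\section{The structure theorem}

For a bicharacter $\gamma\colon\BZ^k\times\BZ^k\to U(1)$, let $\PP_\gamma$ be the
category of finite-dimensional $\BZ^k$-graded Hilbert spaces, braided in degrees
$x,y$ by $\gamma(x,y)$ times the flip. If $\DD_0$ is a unitary braided fusion
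category, then $\DD_0\boxtimes\PP_\gamma$ is the category of $\BZ^k$-graded objects
of $\DD_0$ with finite support, with the braiding multiplied by $\gamma$.

\begin{prop}\label{split}
Every finitely generated reduced category $\DD$ is equivalent, as a unitary
braided category, to a subcategory of $\DD_0\boxtimes\PP_\gamma$ for some unitary
braided fusion category $\DD_0$ and some bicharacter $\gamma$.
\end{prop}
\begin{proof}
The universal grading group $U$ of $\DD$ is a finitely generated abelian group.
Identify its quotient by the torsion subgroup with $\BZ^k$, and write
$\deg V\in\BZ^k$ for the resulting degree of a simple object $V$. The homomorphism
$\mathsf A\to U$ has finite kernel by Theorem \ref{adjoint}, and finite cokernel by
Corollary \ref{orbits}. So $\mathsf A$ has a free abelian subgroup $L$ of finite
index which $\deg$ maps isomorphically onto $n\BZ^k$ for some $n\ge1$.

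For $a\in\mathsf A$ and simple $V$, the monodromy $M_{a,V}$ is a scalar $b(a,V)$.
These scalars define a tensor automorphism of the identity functor which is
trivial on $\DD_\ad$. They therefore give a bicharacter
$b\colon\mathsf A\times U\to U(1)$. Replace $L$ by its subgroup of $h$-th powers,
where $h$ is the order of the torsion subgroup of $U$, and replace $n$ by $hn$.
Then $b$ descends to $L\times\BZ^k$.

Let $e_1,\dots,e_k$ be the standard basis of $\BZ^k$, and let $a_j\in L$ have degree
$ne_j$. We have
\[
b(a_j^n,e_l)=b(a_j,a_l)=b(a_l,a_j)=b(a_l^n,e_j).
\]
So there is a real symmetric matrix $\beta$ with
$b(a_j^n,e_l)=\exp(2\pi i\beta_{jl})$. Put
\[
\gamma(x,y)=\exp\bigl(\pi i\,x^T\beta y/n^2\bigr).
\]
Since $a_j^n$ has degree $n^2e_j$, we get
$\gamma(\deg a,y)\gamma(y,\deg a)=b(a,y)$ for all $a\in L^n$ and $y\in\BZ^k$.

Let $\DD'$ be the tensor $C^*$-category $\DD$ with the unitary braiding
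\[
c'_{V,W}=\gamma(\deg V,\deg W)\inv c_{V,W}.
\]
The objects of $L^n$ are transparent in $\DD'$, so the twist of $\DD'$ restricts
to a homomorphism $L^n\to\{\pm1\}$. Thus $L'=L^{2n}$ generates a subcategory
$\TT$ of transparent objects with trivial twist. Put $\DD_0=\DD'\rtimes\TT$, with
its functor $\FF_0\colon\DD'\to\DD_0$. By (M2),
\[
\DD_0(\FF_0(V),\FF_0(W))\cong\bigoplus_{a\in L'}\DD(a\ot V,W).
\]
As $\deg$ is injective on $L'$, only $a=I$ contributes when $V$ and $W$ are
homogeneous of the same degree. In particular $\FF_0$ takes simple objects to
simple objects. By (M1), every simple object of $\DD_0$ arises in this way, and
$\FF_0(a\ot V)\cong\FF_0(V)$ for $a\in L'$. Since $L'$ has finite index in
$\mathsf A$, Corollary \ref{orbits} shows that $\DD_0$ is a fusion category.

Finally, send a homogeneous object $V$ to $\FF_0(V)$ placed in degree $\deg V$.
This defines a unitary tensor functor $\DD\to\DD_0\boxtimes\PP_\gamma$. It is
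braided by the definition of $c'$, and it is fully faithful by the computation
above.
\end{proof}

\begin{thm}\label{main}
Let $\CC$ be a finitely generated unitary braided category. There exist
\begin{itemize}
\item a unitary braided fusion category $\DD_0$ and a bicharacter $\gamma$ on a
lattice $\BZ^k$,
\item a subcategory $\DD\subset\DD_0\boxtimes\PP_\gamma$, with an action of a
compact Lie group $G$ by unitary braided autoequivalences, and
\item a unitary braided functor $\FF\colon\CC\to\DD$ whose image is fixed by $G$,
\end{itemize}
such that every object of $\DD$ is a summand of some $\FF(V)$, and $\FF$ induces
isomorphisms
\[
\CC(V,W)\cong\DD(\FF(V),\FF(W))^G
\]
for all $V,W\in\CC$. The transparent objects of $\CC$ with trivial twist form a
subcategory equivalent to $\Rep(G)$.
\end{thm}
\begin{proof}
Let $\TT\simeq\Rep(G)$ be the subcategory in the last sentence, and put
$\DD=\CC\rtimes\TT$. This category is finitely generated by (M1) and reduced by
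Lemma \ref{reduce}. So Proposition \ref{split} and (M3) give everything except
that the compact group $G$ is a Lie group. For this we exhibit a faithful
finite-dimensional representation.

Choose a self-dual generator $X$ of $\CC$ containing $I$, and put $Y=\FF(X)$.
Write $\id_Y=\sum_jp_j$ with minimal projections $p_j$, and let $x_j\in\BZ^k$ be
the degree of the range of $p_j$. By the rearrangement lemma of Steinitz
\cite{St}, there is a finite set $\Sigma\subset\BZ^k$ with the following property:
any finite sequence of vectors $x_j$ with sum zero can be reordered so that all
its partial sums lie in $\Sigma$. Only finitely many simple objects of $\DD$ have
their degree in $\Sigma$. Choose $n_0$ so that all of them are summands of
$Y^{\ot n_0}$.

Suppose that $g\in G$ acts trivially on the spaces $\DD(Y^{\ot a},Y^{\ot b})$ with
$a,b\le n_0+1$. We show that $g$ fixes every morphism $\phi\colon I\to Y^{\ot n}$.
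We may assume that $\phi=(p_{j_1}\ot\dots\ot p_{j_n})\phi$ and
$x_{j_1}+\dots+x_{j_n}=0$. The braidings between copies of $Y$ are fixed by $g$.
After composing $\phi$ with a braid, we may therefore assume that all partial sums
$x_{j_1}+\dots+x_{j_l}$ lie in $\Sigma$. By semisimplicity, $\phi$ is then a linear
combination of morphisms
\[
(t_1\ot\id_{Y^{\ot(n-1)}})(t_2\ot\id_{Y^{\ot(n-2)}})\cdots t_n,
\qquad t_l\colon V_l\to V_{l-1}\ot Y,
\]
where the $V_l$ are simple with degrees in $\Sigma$, and $V_0=V_n=I$. Choose
isometries $\iota_l\colon V_l\to Y^{\ot n_0}$. The displayed morphism is built, by
composition and tensoring with identities, from $\iota_n$, $\iota_0^*$ and the
morphisms
\[
(\iota_{l-1}\ot\id_Y)\,t_l\,\iota_l^*\in\DD(Y^{\ot n_0},Y^{\ot(n_0+1)}).
\]
All of these are fixed by $g$, and so is $\phi$.

Every simple object of $\TT$ is a summand of some $X^{\ot n}$. By (M2), every
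irreducible representation of $G$ thus occurs in some $\DD(I,Y^{\ot n})$. Hence
$g=1$, and $G$ acts faithfully on
$\bigoplus_{a,b\le n_0+1}\DD(Y^{\ot a},Y^{\ot b})$.
\end{proof}

\section{Dimensions, twists and indicators}

The first consequence needs no finiteness assumption at all.

\begin{cor}\label{dimensions}
The dimension of any object of a unitary braided category is the dimension of an
object of a unitary braided fusion category. In particular, it is a cyclotomic
integer.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to the subcategory generated by the object. The functor
$\FF$ preserves dimensions, and so does forgetting the $\BZ^k$-grading. Dimensions
in a unitary fusion category are Frobenius-Perron dimensions, which are cyclotomic
integers by \cite[Theorem 8.51]{ENO} and its corollaries.
\end{proof}

The sectors of finite index of an irreducible conformal net form a unitary braided
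category, and the index of a sector is the square of its dimension
\cite{FRS,Lo,GL}. Hence:

\begin{cor}
The statistical dimension and the Jones index of a finite index sector of an
irreducible conformal net, rational or not, are cyclotomic integers.
\end{cor}

Recall from \cite{NS1} that the indicator $\nu_n(V)$ is the trace of the rotation
operator $E_V^{(n)}$ on $\CC(I,V^{\ot n})$.

\begin{cor}
Let $\CC$ be a finitely generated unitary braided category in which $I$ is the only
transparent simple object.
\begin{enumerate}
\item If $\CC$ has finitely many invertible objects, then it is a modular fusion
category.
\item If $V$ is simple, the quotient of any two eigenvalues of $c_{V,V}$ is a root
of unity. If moreover $I$ occurs in a positive tensor power of $V$, then $\theta_V$
is a root of unity.
\item For every object $V$, the sequence $\nu_n(V)$ is periodic.
\end{enumerate}
\end{cor}
\begin{proof}
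Part (1) follows from Corollary \ref{orbits}. For the rest, regard $\CC$ as a
subcategory of $\DD_0\boxtimes\PP_\gamma$, by Proposition \ref{split}. A simple
object $V$ is a simple object $V_0$ of $\DD_0$ placed in some degree $x$. Then
$c_{V,V}=\gamma(x,x)c_{V_0,V_0}$, and $c_{V_0,V_0}$ has finite order by Vafa's
theorem. If $I$ occurs in a positive power of $V$, then $x=0$ and
$\theta_V=\theta_{V_0}$. This proves (2).

Indicators are additive and invariant under pivotal equivalences
\cite[Corollaries 7.8 and 4.4]{NS1}, so in (3) we may take $V$ simple. If $x\ne0$,
then $\nu_n(V)=0$ for all $n\geq1$. If $x=0$, then $\nu_n(V)=\nu_n(V_0)$, which is
periodic by \cite{NS2}.
\end{proof}

\begin{remark}
Both hypotheses of Theorem \ref{main} are needed. For $0<q<1$, the representations
of $SU_q(2)$ form a tensor $C^*$-category with a non-unitary braiding, in which the
dimension $q+q\inv$ varies continuously. The union of the Deligne powers of the
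Fibonacci category is an infinite unitary braided category without non-trivial
transparent or invertible simple objects, and it is not finitely generated.
\end{remark}

\section{Finiteness II}

In this section $\CC$ is a semisimple ribbon category, not assumed to be unitary.
We write $\len(X)$ for the length of an object $X$. Following \cite{De}, we say
that $\CC$ has \emph{moderate growth} if for every $X$ there is a constant $C$ with
$\len(X^{\ot n})\le C^n$ for all $n$. We call the $S$-matrix \emph{non-degenerate}
if the functions $U\mapsto s_{A,U}$ on $\Irr(\CC)$, for $A\in\Irr(\CC)$, are
linearly independent. For fusion categories this is the usual notion of modularity.

We need the rotation operators in the presence of one extra strand. They are a
special case of the operators behind the generalized indicators of \cite{NS3}. For
objects $V,W$ put
\[
\rho_{V,W}=c_{V,W}(\theta_V\ot\id_W)\colon V\ot W\to W\ot V.
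\]
The hexagon axioms and the formula for $\theta_{V\ot V'}$ give
$\rho_{V',W\ot V}\,\rho_{V,V'\ot W}=\rho_{V\ot V',W}$. For a further object $B$ put
\[
\rho^B_{V,W}=(\id_W\ot c_{B,V})\,\rho_{V,W\ot B}\colon V\ot W\ot B\to W\ot V\ot B.
\]
By naturality of the braiding, the same identity holds for $\rho^B$:
\begin{equation}\label{cocycle}
\rho^B_{V',W\ot V}\,\rho^B_{V,V'\ot W}=\rho^B_{V\ot V',W}.
\end{equation}

\begin{defn}
Let $R^{(n)}_{V,B}=\rho^B_{V,V^{\ot(n-1)}}$, an automorphism of $V^{\ot n}\ot B$. For
simple objects $A,B$, let $\nu_n^{A,B}(V)$ be the trace of composition with
$R^{(n)}_{V,B}$ on $\CC(A,V^{\ot n}\ot B)$.
\end{defn}

For $A=B=I$ this is the indicator $\nu_n(V)$. By \eqref{cocycle} and induction,
\begin{equation}\label{power}
\bigl(R^{(n)}_{V,B}\bigr)^n=\rho^B_{V^{\ot n},I}
=\theta_{V^{\ot n}\ot B}\,(\id\ot\theta_B\inv).
\end{equation}
So the $n$-th power of the operator on $\CC(A,V^{\ot n}\ot B)$ is the scalar
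$\theta_A/\theta_B$.

For modular fusion categories, the following identity is a case of the
equivariance of generalized indicators under the modular group \cite{NS3}. It
involves only finite sums, and it holds in general.

\begin{lem}\label{torus}
For simple objects $B,U$ and any object $V$,
\[
\sum_{A\in\Irr(\CC)}\nu_n^{A,B}(V)\,s_{A,U}
=\sum_{W\in\Irr(\CC)}[V\ot U:W]\left(\frac{\theta_W}{\theta_U}\right)^ns_{W,B}.
\]
\end{lem}
\begin{proof}
Split the three-sphere into two solid tori. Color their cores, which form a
positive Hopf link with zero framings, by $B$ and $U$. On the common boundary torus
take a simple closed curve that links $B$ once and $U$ exactly $n$ times. Color it
by $V$, and give it the framing induced by the torus. We evaluate this ribbon link
in two ways.

In the solid torus with core $B$, the curve winds $n$ times in the direction of the
core and once around it. So the curve and the core form the closure of the ribbon
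braid $R^{(n)}_{V,B}$, and $U$ is the axis of this closed braid. The invariant of the
link is
\[
\ptr\bigl(M_{V^{\ot n}\ot B,U}\,(R^{(n)}_{V,B}\ot\id_U)\bigr).
\]
Decomposing $V^{\ot n}\ot B$ into isotypical components gives the left hand side.

In the solid torus with core $U$, the curve winds once in the direction of the core
and $n$ times around it. So the curve and this core form the closure of
\[
M_{V,U}^n\,(\theta_V^n\ot\id_U)=\theta_{V\ot U}^n\,(\id_V\ot\theta_U^{-n}),
\]
with axis $B$. Decomposing $V\ot U$ gives the right hand side.
\end{proof}

\begin{thm}\label{converse}
Let $\CC$ be a finitely generated semisimple ribbon category of moderate growth
with non-degenerate $S$-matrix. Then $\CC$ is a fusion category if and only if its
twist has finite order.
\end{thm}
\begin{proof}
If $\CC$ is a fusion category, the twist has finite order by Vafa's theorem.
Conversely, suppose that $\theta^N=\id$. Let $V$ be a self-dual generator of $\CC$,
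and let $B$ be simple. For $n=N$, the right hand side in Lemma \ref{torus} is
\[
s_{V\ot U,B}=\chi_B(V)\,s_{B,U}.
\]
This holds for all $U$, so non-degeneracy gives
\[
\chi_B(V)=\nu_N^{B,B}(V).
\]
By \eqref{power}, $\chi_B(V)$ is therefore a sum of $m_B=[V^{\ot N}\ot B:B]$ roots of
unity of order dividing $N$.

The numbers $m_B$ are bounded independently of $B$. Indeed, choose $C$ with
$\len(V^{\ot n})\le C^n$ for all $n$. Then for every $j\ge1$
\[
m_B^j\le[V^{\ot Nj}\ot B:B]=\dim\CC(B\ot B\du,V^{\ot Nj})\le\len(B\ot B\du)\,C^{Nj},
\]
and letting $j\to\infty$ gives $m_B\le C^N$.

Thus the values $\chi_B(V)$, for $B\in\Irr(\CC)$, form a finite set. Let $p$ be a
monic polynomial vanishing on it. The element $x=p([V])$ of $K(\CC)\ot\BC$ satisfies
$\chi_B(x)=0$ for all $B$. By non-degeneracy again, $x=0$. So the powers of $[V]$
span a finite-dimensional space, and only finitely many simple objects occur in the
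tensor powers of $V$. Since $V$ is a self-dual generator, these are all the simple
objects of $\CC$.
\end{proof}

\begin{remark}
Theorems \ref{main} and \ref{converse} leave open the structure of non-unitary
semisimple ribbon categories of moderate growth whose twist has infinite order.
These include the representation categories of quantum groups at generic
parameters. We do not know whether such quantum groups are the only further
ingredient needed for a classification.
\end{remark}

\end{document}
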